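\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Hyp{\mathbb{H}}
\def\B{\mathcal{B}}
\def\vol{\operatorname{vol}}
\def\eps{\varepsilon}

\title{Counting and Mixing in Infinite Measure above Half the Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a Hadamard manifold of dimension $n\geq 2$ with sectional curvature $-B^2\leq K_X\leq -1$. Let $\Gamma$ be a {\em Kleinian group} of $X$, by which we mean a discrete, torsion-free, non-elementary group of isometries, and set $\bar X=\Gamma\backslash X$. We study the {\em orbital function} and the {\em Poincar\'e series}
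$$v_\Gamma(x,y;R)=\sharp\{\gamma\in\Gamma : d(x,\gamma y)\leq R\},\qquad P_\Gamma(x,y,s)=\sum_{\gamma\in\Gamma}e^{-sd(x,\gamma y)}.$$
The exponential growth rate $\delta=\delta_\Gamma$ of the first is the abscissa of convergence of the second. The group is {\em divergent} or {\em convergent} according to the behaviour of the series at $s=\delta$. We denote by $(\mu_x)_{x\in X}$ a Patterson density of $\Gamma$, by $m_\Gamma$ the associated Bowen--Margulis measure on the unit tangent bundle $U\bar X$, and by $(\phi_t)$ the geodesic flow. The notation $f\sim g$ means that $f/g\to1$ at infinity, and $f\asymp g$ that $f/g$ eventually stays between two positive constants.

The general result of the subject is the following.

\begin{theo}[Margulis \cite{Ma}, Roblin \cite{R1}]\label{MR}
Assume that the length spectrum of $\Gamma$ is non-arithmetic\footnote{That is, the lengths of the closed geodesics of $\bar X$ generate a dense subgroup of $\R$. This is automatic if $n=2$, if $X=\Hyp^n$, or if the limit set is the whole of $\partial X$; see \cite{Da,R1}.}. Then $\delta e^{-\delta R}v_\Gamma(x,y;R)$ tends to $\|\mu_x\|\,\|\mu_y\|/\|m_\Gamma\|$ if $m_\Gamma$ is finite, and to $0$ if $m_\Gamma$ is infinite.
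\end{theo}

In infinite measure, this gives no equivalent of $v_\Gamma$ and says nothing on the distribution of the orbit. Such information has been obtained for special families. Abelian covers are treated by Pollicott--Sharp \cite{PS} and Oh--Pan \cite{OP}, and closed geodesics in nilpotent covers of hyperbolic surfaces by Katsuda \cite{Ka}. Dal'Bo, Peign\'e, Picaud and Sambusetti \cite{DPPS} asked how irregular $v_\Gamma$ can be. They constructed {\em exotic} lattices, in which a parabolic subgroup has exponent $\delta$, with $v_\Gamma\asymp e^{\delta R}R^{\kappa-1}/L(R)$ for $1/2<\kappa<1$ and $L$ slowly varying. Exotic Schottky groups were then studied by Vidotto \cite{Vi} and Peign\'e--Tapie--Vidotto \cite{PTV}. In $\Hyp^n$ one can also use the Laplacian, whose spectrum detects $\delta$ when $\delta>(n-1)/2$; see Sullivan \cite{Su} and Boulanger \cite{Bo}. Each of these works needs a coding of the group or constant curvature.

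We show that regularity follows from a single inequality between two exponents, with no assumption on the structure of $\Gamma$. Let $W$ be the closed $r$-neighbourhood of the convex hull of the limit set, for some $r\geq1$. The {\em entropy of the convex hull} is
$$\omega_\Gamma=\limsup_{R\to\infty}\frac1R\log\,\sup_{x\in W}\vol\big(W\cap B(x,R)\big).$$
It does not depend on $r$, since the curvature is pinched. Our hypothesis is
\begin{equation}\tag{G}
\delta_\Gamma>\omega_\Gamma/2 .
\end{equation}
It holds for every group with $\delta_\Gamma>(n-1)B/2$. It also holds for every subgroup $\Gamma$ of a convex cocompact group $\Gamma_0$ with $\delta_\Gamma>\delta_{\Gamma_0}/2$, because then $\omega_\Gamma\leq\delta_{\Gamma_0}$. So even in $\Hyp^n$ it allows arbitrarily small exponents. Exotic groups never satisfy it (Remark \ref{exotic}).

We call {\em rate function} a non-increasing function $f:[0,\infty[\,\to\,]0,\infty[$ such that $\log f$ is convex and $\log f(R)=o(R)$. Our first result needs neither divergence nor non-arithmeticity.

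\begin{theo}\label{coarse}
If $\Gamma$ satisfies {\rm (G)}, there is a rate function $f$ such that $v_\Gamma(x,y;R)\asymp e^{\delta R}f(R)$ for all $x,y\in X$.
\end{theo}

For instance, every convergent group satisfying (G) has $v_\Gamma=o(e^{\delta R}/R)$, since $f$ is then monotone and integrable. The main theorem extends the counting, equidistribution and mixing theorems of Margulis and Roblin to infinite measure. We write $D_p$ for the Dirac mass at $p$, and $\hat X=X\cup\partial X$.

\begin{theo}\label{main}
Let $\Gamma$ be a divergent Kleinian group satisfying {\rm (G)}, with non-arithmetic length spectrum. There is a rate function $f_\Gamma$ with the following properties, for all $x,y\in X$ and all $F_1,F_2\in C_c(U\bar X)$.

\noindent{\bf (i)} $\displaystyle v_\Gamma(x,y;R)\sim\frac{\|\mu_x\|\,\|\mu_y\|}{\delta}\,e^{\delta R}f_\Gamma(R)$.

\noindent{\bf (ii)} $\displaystyle \frac{\delta e^{-\delta R}}{f_\Gamma(R)}\sum_{d(x,\gamma y)\leq R}D_{\gamma y}\otimes D_{\gamma^{-1}x}\longrightarrow\mu_x\otimes\mu_y$ weakly on $\hat X\times\hat X$.

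\noindent{\bf (iii)} $\displaystyle \frac1{f_\Gamma(t)}\int F_1\cdot F_2\circ\phi_t\,dm_\Gamma\longrightarrow m_\Gamma(F_1)\,m_\Gamma(F_2)$ as $t\to+\infty$.

\noindent{\bf (iv)} $\displaystyle \frac{\delta e^{-\delta R}}{f_\Gamma(R)}\sum_{c}\int_cF_1\longrightarrow m_\Gamma(F_1)$, where $c$ runs over the primitive periodic orbits of length at most $R$, endowed with arclength.
\end{theo}

By Theorem \ref{MR}, $f_\Gamma$ decreases to $1/\|m_\Gamma\|$, which is $0$ in infinite measure. The theorem applies for instance to all covers of linear volume growth, regular or not, of closed negatively curved manifolds (Remark \ref{linear}).

Since $f_\Gamma$ is monotone, it can be read off the Poincar\'e series at real values of $s$.

\begin{coro}\label{renewal}
Let $\Gamma$ be as in Theorem \ref{main}, let $0<\kappa\leq1$ and let $L$ be slowly varying. Put $c_\kappa=\int_0^\infty t^{\kappa-1}e^{-t}dt$. Then $P_\Gamma(x,y,\delta+1/R)\sim R^{\kappa}L(R)$ if and only if
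$$v_\Gamma(x,y;R)\sim\frac{1}{\delta c_\kappa}\,e^{\delta R}R^{\kappa-1}L(R).$$
\end{coro}

The restriction $\kappa>1/2$, which comes from renewal theory with infinite mean \cite{GL} and appears in \cite{DPPS}, plays no role here.

Infinite regular covers are usually convergent. For them we obtain the following result, with no assumption on the deck group in its first part.

\begin{theo}\label{covers}
Let $\Gamma_0$ be a convex cocompact Kleinian group, for instance the fundamental group of a closed manifold. Let $\Gamma\neq\{1\}$ be a normal subgroup of $\Gamma_0$ with non-arithmetic length spectrum.

\noindent{\bf (i)} For all $x,y\in X$ and $a\in\R$, the ratio $v_\Gamma(x,y;R+a)/v_\Gamma(x,y;R)$ tends to $e^{\delta a}$. Moreover $e^{-\delta R}v_\Gamma(x,x;R)$ is equivalent to a rate function.

\noindent{\bf (ii)} If $\Gamma_0/\Gamma$ is amenable, all the conclusions of Theorem \ref{main} hold, with $(\mu_x)$ the Patterson density of $\Gamma_0$ and $m_\Gamma$ the lift of $m_{\Gamma_0}$.
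\end{theo}

Finally, the constant $1/2$ in (G) cannot be lowered in Theorems \ref{coarse} and \ref{main}. Since $\omega_\Gamma\leq1$ in $\Hyp^2$, this is shown by the following examples.

\begin{theo}\label{sharp}
For every $\delta\in\,]0,1/2[$ there is a divergent Kleinian group of $\Hyp^2$ with exponent $\delta$ such that $e^{-\delta R}v_\Gamma(o,o;R)$ is not comparable to any non-increasing function.
\end{theo}

\noindent{\bf Remark.} The model for Theorem \ref{main} is Orey's strong ratio limit theorem for reversible recurrent Markov chains \cite{Or}, where the return probabilities at even times are log-convex by the Cauchy--Schwarz inequality. The model for Theorem \ref{covers}(ii) is Avez's theorem on amenable groups \cite{Av}; see \cite{GT} for ratio limits in group extensions of Gibbs--Markov maps. Averages over large spheres in $L^2$, and the role of half the entropy for them, occur in the work of Coulon, Dal'Bo and Sambusetti \cite{CDS}.

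The geodesic flow has no self-adjoint generator to which Orey's argument would apply. We show instead that, under (G), a smoothed orbital function at time $R+T$ is nearly the scalar product of two vectors which depend on $R$ and on $T$ separately. This holds up to a constant factor in Section 3, and up to a factor $1+\eps$ in Section 4. Sections 5 and 6 identify the limits of the normalized orbital measures, and Section 7 contains the examples. We do not obtain an equivalent of $v_\Gamma$ for general convergent groups, and we do not treat the case $\delta_\Gamma=\omega_\Gamma/2$.

\section{Geometry of the convex hull}

\subsection{Landscape}

Fix an origin $o\in X$ and let $\Lambda$ be the limit set of $\Gamma$. The Busemann cocycle is $\B_\xi(x,y)=\lim_{z\to\xi}d(x,z)-d(y,z)$. The Gromov product $(y|z)_x=\frac12\big(d(x,y)+d(x,z)-d(y,z)\big)$ extends continuously to $y,z\in\hat X$, with values in $[0,\infty]$, and
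\begin{equation}\label{bus}
\B_\xi(y,x)=d(x,y)-2(y|\xi)_x .
\end{equation}
Since $X$ is CAT$(-1)$, any four points of $X$ satisfy (see \cite{NS})
\begin{equation}\label{strong}
e^{-(y|z)_x}\leq e^{-(y|w)_x}+e^{-(w|z)_x}.
\end{equation}

A {\em conformal density} of $\Gamma$ is a family $(\mu_x)$ of finite measures on $\partial X$ with $\gam$-equivariance $\gamma_*\mu_x=\mu_{\gamma x}$ and $d\mu_x(\xi)=e^{-\delta\B_\xi(x,y)}d\mu_y(\xi)$. A vector $v\in UX$ based at $p$ has Hopf coordinates $(v^-,v^+,s)$, where $s=\B_{v^+}(o,p)$. The measure $m_\Gamma$ is induced by
$$d\tilde m=e^{2\delta(v^-|v^+)_o}\,d\mu_o(v^-)\,d\mu_o(v^+)\,ds .$$
We use the following facts, which hold whether $m_\Gamma$ is finite or not.

\begin{prop}[{\cite[Chapters 1 and 2]{R1}}]\label{ergodic}
Let $\Gamma$ be divergent.

\noindent{\rm (a)} Every conformal density is a multiple of the Patterson density $(\mu_x)$. This density has no atoms, and $\Gamma$ acts ergodically on $(\partial X\times\partial X,\mu_o\otimes\mu_o)$.

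\noindent{\rm (b)} If the length spectrum is non-arithmetic, the action $\gamma(\xi,u)=(\gamma\xi,u+\B_\xi(\gamma^{-1}o,o))$ on $\partial X\times\R$ is ergodic for the class of $\mu_o\otimes du$.
\end{prop}

\subsection{Volume estimates}

From here to the end of Section 6 we assume (G), and we choose $r$ so that $o\in W$. The set $W$ is convex and $\Gamma$-invariant, and it contains the rays $[o,\xi[$ for $\xi\in\Lambda$. Fix $\alpha>0$ with $\omega_\Gamma<2\delta-4\alpha$. For $x\in W$ and $R\geq0$ we have
\begin{equation}\label{vol}
\vol(W\cap B(x,R))\leq Ce^{(2\delta-4\alpha)R},\qquad\vol(W\cap B(x,1))\geq1/C .
\end{equation}
Here and below, the constants $C$ are uniform with respect to points of $W$.

Given $y,z\in W$, we locate a point $x$ with respect to the segment $[y,z]$ by
$$\tau=(x|z)_y\in[0,d(y,z)],\qquad j=(y|z)_x\geq0 .$$
These coordinates satisfy
\begin{equation}\label{coord}
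d(x,y)=\tau+j,\qquad d(x,z)=d(y,z)-\tau+j .
\end{equation}

\begin{lem}\label{lens}
Let $y,z\in W$, $\xi\in\Lambda$ and $R,T,k\geq0$, and let $I$ be an interval.

\noindent{\rm (i)} $\vol\big(W\cap B(y,R)\cap B(z,T)\big)\leq Ce^{(\delta-2\alpha)(R+T-d(y,z))}$.

\noindent{\rm (ii)} The integral of $e^{-2\delta j}$ over $\{x\in W:\tau\in I,\ k\leq j\leq k+1\}$ is at most $C(1+|I|)e^{-4\alpha k}$.

\noindent{\rm (iii)} $\vol\{x\in W: d(o,x)\leq T+1,\ T+\B_\xi(x,o)\leq k\}\leq Ce^{(\delta-2\alpha)k}$.
\end{lem}

\begin{proof}
(i) Put $d=d(y,z)$ and $h=(R+T-d)/2$. We may assume $h\geq0$. If $|R-T|\geq d$, the smaller ball has radius at most $h$ and (\ref{vol}) applies. Otherwise let $p\in[y,z]$ satisfy $d(y,p)=R-h$ and $d(z,p)=T-h$. For any $x$, inequality (\ref{strong}) based at $p$ shows that $(y|x)_p$ or $(z|x)_p$ is at most $\log2$. So the intersection of the two balls lies in $B(p,h+2\log2)$, and (\ref{vol}) applies again.

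(ii) If $I=[t,t+1]$, then by (\ref{coord}) the domain lies in $B(y,t+k+2)\cap B(z,d-t+k+1)$. Apply (i), and cover a general interval by unit intervals.

(iii) Apply (i) to $B(o,T+1)\cap B(z,d(o,z)-T+k+1)$, let $z\to\xi$ along $[o,\xi[$, and use Fatou's lemma.
\end{proof}

\begin{remark}\label{exotic}
A parabolic subgroup $P\subset\Gamma$ fixing $\xi$ satisfies $\B_\xi(po,o)=0$ for $p\in P$. Taking $k=T+1$ in (iii) gives $\delta_P\leq\delta-2\alpha$. Thus (G) implies the critical gap property of \cite{DPPS}.
\end{remark}

\section{Proof of Theorem \ref{coarse}: coarse convexity}

\subsection{A Cauchy--Schwarz inequality}

For $x,y\in W$ and $R\geq0$, set
$$N_{x,y}=\sum_{\gamma\in\Gamma}e^{-\delta d(x,\gamma y)}D_{d(x,\gamma y)},\qquad N^*_{x,y}(R)=\sup_{S\geq0}e^{-\alpha|S-R|}N_{x,y}[S,S+1].$$
By the definition of $\delta$, the function $N^*_{x,y}$ is finite and $\limsup\frac1R\log N^*_{x,y}(R)=0$. Its logarithm is $\alpha$-Lipschitz.

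\begin{prop}\label{CS}
For all $x,y\in W$ and $R,T\geq0$,
$$N^*_{x,y}(R+T)^2\leq C\,N^*_{x,x}(2R)\,N^*_{y,y}(2T).$$
\end{prop}

\begin{proof}
The function $b_{x,R}(z)=e^{-\delta R}v_\Gamma(z,x;R+2)$ belongs to $L^2(\Gamma\backslash W)$. Unfolding gives
$$\langle b_{x,R},b_{y,T}\rangle=e^{-\delta(R+T)}\sum_{\gamma}\vol\big(W\cap B(x,R+2)\cap B(\gamma y,T+2)\big).$$
If $d(x,\gamma y)\in[R+T,R+T+1]$, both balls contain a unit ball centred on $[x,\gamma y]$. By (\ref{vol}) and Lemma \ref{lens}(i),
\begin{equation}\label{gram}
\frac1C N_{x,y}[R+T,R+T+1]\leq\langle b_{x,R},b_{y,T}\rangle\leq C\int_{[0,R+T+4]}e^{-2\alpha(R+T-S)}dN_{x,y}(S).
\end{equation}
The last integral is at most $CN^*_{x,y}(R+T)$.

Now write any $S\geq0$ as $R'+T'$, with $R',T'\geq0$ and $|R'-R|+|T'-T|=|S-R-T|$. By (\ref{gram}) and the Cauchy--Schwarz inequality,
$$N_{x,y}[S,S+1]^2\leq CN^*_{x,x}(2R')N^*_{y,y}(2T')\leq Ce^{2\alpha|S-R-T|}N^*_{x,x}(2R)N^*_{y,y}(2T).$$
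Take the supremum over $S$.
\end{proof}

\begin{remark}\label{linear}
Let $\Gamma$ be a non-elementary subgroup of infinite index in a cocompact Kleinian group of exponent $\delta_0$. Let $V(R)$ be the volume of the ball of radius $R$ about the image of $o$ in $\bar X$. Balls in $X$ have volume $\asymp e^{\delta_0R}$, so (\ref{gram}) holds with $X$ and $\delta_0$ in place of $W$ and $\delta$. As $\int b_{o,R}\asymp1$, we have $\|b_{o,R}\|^2\geq1/(CV(R+2))$. Summing (\ref{gram}) over integers $R=T$ shows that $P_\Gamma(o,o,\delta_0)=\infty$ as soon as $\sum1/V(R)=\infty$. Such a group has the Patterson density of the lattice, satisfies all the hypotheses of Theorem \ref{main}, and has $\|m_\Gamma\|=\infty$.
\end{remark}

\subsection{Approximately convex functions}

The next lemma is classical \cite{HU,NN}.

\begin{lem}\label{HU}
Let $G$ be a locally bounded function on an interval, with $G(\frac{a+b}2)\leq\frac12(G(a)+G(b))+\eps$ for all $a,b$. Then on every segment, $G$ exceeds its chord by at most $2\eps$. Hence its convex envelope $G_*$ satisfies $G-2\eps\leq G_*\leq G$.
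\end{lem}

\begin{proof}
Subtract the chord over $[a,b]$, and let $M$ be the supremum of the difference on $[a,b]$. Each point of $[a,b]$ is the midpoint of an endpoint and of a point of $[a,b]$, so $M\leq M/2+\eps$. Finally, $G_*(R)$ is the infimum of the values at $R$ of the chords over segments containing $R$.
\end{proof}

Let $f$ be a rate function. By convexity, the slope of $\log f$ between $R$ and any other point lies between $\frac1R\log(f(R)/f(0))$ and $0$. So for every $\eps>0$ and all large $R$,
\begin{equation}\label{slow}
e^{-\eps|u|}f(R)\leq f(R+u)\leq e^{\eps|u|}f(R)\qquad(u\geq-R).
\end{equation}

\begin{prop}\label{fx}
There is a constant $C_0$ such that, for every $x\in W$, some rate function $f_x$ satisfies
$$f_x\leq N^*_{x,x}\leq C_0f_x\quad\text{on }[0,\infty[,\qquad N_{x,x}[R-C_0,R+C_0]\geq\tfrac12f_x(R)\quad\text{for }R\geq R_0(x).$$
\end{prop}

\begin{proof}
By Proposition \ref{CS}, Lemma \ref{HU} applies to $\log N^*_{x,x}$ with an error independent of $x$. Let $\log f_x$ be its convex envelope. Then $f_x\leq N^*_{x,x}\leq Cf_x$. The convex function $\log f_x$ has asymptotic slope $0$, so it is non-increasing and $f_x$ is a rate function.

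By (\ref{slow}), for $R$ large and all $S\geq0$,
$$e^{-\alpha|S-R|}N_{x,x}[S,S+1]\leq Ce^{-\alpha|S-R|/2}f_x(R).$$
This is less than $f_x(R)/2$ once $|S-R|$ exceeds a constant independent of $x$. Since the supremum over $S$ is at least $f_x(R)$, the last assertion follows.
\end{proof}

From now on we put
$$f=f_o,\qquad g(R)=e^{-\delta R}v_\Gamma(o,o;R)=\int_{[0,R]}e^{-\delta(R-S)}dN_{o,o}(S).$$

\begin{proof}[Proof of Theorem \ref{coarse}]
Since $\alpha<\delta$, we have $g\leq CN^*_{o,o}\leq Cf$. The window $[R-2C_0,R]$ gives $g(R)\geq f(R)/C$ for large $R$. Changing the base points changes distances by a bounded amount, so the general case follows from (\ref{slow}).
\end{proof}

\section{From coarse to asymptotic convexity}

The constant in Proposition \ref{CS} is due to the thickness of $W$, which varies along a geodesic. In this section we compensate for it by weights, and prove the following.

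\begin{prop}\label{convex}
If $g(R+a)/g(R)\to1$ for every $a\in\R$, then $g$ is equivalent to a rate function.
\end{prop}

\subsection{The thickness of the hull along a segment}

For $y,z\in W$, let $\nu_{y,z}$ be the image of the measure $e^{-2\delta j}1_W\,dx$ under $x\mapsto\tau$, in the coordinates (\ref{coord}). It is a measure on $[0,d(y,z)]$, and the reflection of this interval sends it to $\nu_{z,y}$.

\begin{lem}\label{thick}
{\rm (i)} For every interval $I$, $\nu_{y,z}(I)\leq C(1+|I|)$. If $I\subset[0,d(y,z)]$ and $|I|\geq2$, then $\nu_{y,z}(I)\geq|I|/C$.

\noindent{\rm (ii)} If $x\in W$ and $0\leq t\leq(x|z)_y$, then $\big|\nu_{y,z}[0,t]-\nu_{y,x}[0,t]\big|\leq C$.
\end{lem}

\begin{proof}
The upper bound in (i) is Lemma \ref{lens}(ii). For the lower bound, apply (\ref{vol}) to disjoint unit balls centred on $[y,z]$.

For (ii), let $w\in W$ satisfy $s:=(w|z)_y\leq t-1$. By (\ref{strong}), $|e^{-(w|x)_y}-e^{-s}|\leq e^{-t}$. Therefore $(w|x)_y\leq t$, and
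$$(y|x)_w-(y|z)_w=s-(w|x)_y\leq e^{s-t}.$$
It follows that
$$\nu_{y,x}[0,t]\geq\int_{[0,t-1]}(1-2\delta e^{s-t})\,d\nu_{y,z}(s)\geq\nu_{y,z}[0,t]-C .$$
The roles of $x$ and $z$ are symmetric.
\end{proof}

We would like to divide by the local density of $\nu_{y,z}$. But in a scalar product, the weight of a point $x$ must be a product of two factors, one which sees only $[x,y]$ and one which sees only $[x,z]$. We therefore divide by the geometric mean of the densities on the two sides of $x$. The next lemma shows that this works on average over scales, for every segment.

Fix $\eps\in\,]0,1/2[$, and put $J=\lceil\eps^{-2}\rceil$ and $A_i=\eps^{-i-1}$ for $0\leq i\leq J$. The implied constants in this section do not depend on $\eps$.

\begin{lem}\label{scales}
Let $I$ be a bounded interval and $I^*$ its $2A_J$-neighbourhood. Let $\nu$ be a measure with $1/C\leq\nu(I')/|I'|\leq C$ for all intervals $I'\subset I^*$ of length at least $2$. Put
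$$\rho_i^-(\tau)=\nu[\tau-A_i,\tau]/A_i,\qquad\rho_i^+(\tau)=\nu[\tau,\tau+A_i]/A_i .$$
Then
$$\frac1J\sum_{i=1}^J\int_I\frac{d\nu}{\sqrt{\rho_i^-\rho_i^+}}=|I|+O(\eps|I|+A_J).$$
\end{lem}

\begin{proof}
On $I$, the function $\Phi_i=(\rho_i^-\rho_i^+)^{-1/2}$ is bounded, and it varies by $O(\eps)$ over a distance $A_{i-1}=\eps A_i$. By Fubini's theorem,
$$\int_I\Phi_i\,d\nu=\int_I\Phi_i\,\rho^+_{i-1}\,d\tau+O(\eps|I|+A_J).$$
Moreover $|\Phi_i\rho^+_{i-1}-1|\leq C|\rho_i^--\rho_{i-1}^+|+C|\rho_i^+-\rho_{i-1}^+|$. So it suffices to prove
\begin{equation}\label{square}
\frac1J\sum_{i=1}^J\int_I|\rho_i^\pm-\rho^+_{i-1}|\,d\tau\leq C\eps|I^*| .
\end{equation}

The function $k(\tau)=\nu(I^*\cap[\tau,\tau+1])$ satisfies $\|k\|_2^2\leq C|I^*|$. Let $u_i^-$ and $u_i^+$ be the uniform probability measures on $[0,A_i]$ and $[-A_i,0]$. On $I$ we have $\rho_i^\pm=k*u_i^\pm+O(\eps)$. The Fourier transforms satisfy
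$$|\hat u_i^\pm(\theta)-\hat u_{i-1}^+(\theta)|\leq C\min\big(1,\ A_i|\theta|,\ (A_{i-1}|\theta|)^{-1}\big).$$
The sum over $i$ of the squares is bounded, as it consists of two geometric series and at most one further term. By Plancherel's theorem, $\sum_i\|k*u_i^\pm-k*u^+_{i-1}\|_2^2\leq C|I^*|$. Since $J^{-1/2}\leq\eps$, the Cauchy--Schwarz inequality gives (\ref{square}).
\end{proof}

\subsection{Proof of Proposition \ref{convex}}

For $x,y\in W$ with $d(x,y)\geq A_J$, put
$$\rho_i(x,y)=\nu_{y,x}[d(x,y)-A_i,\,d(x,y)]/A_i .$$
This quantity is $\Gamma$-invariant and lies in $[1/C,C]$. Let $H=A_J/\eps$. For $R\geq H+2A_J$, define $\Psi_R\in L^2(\Gamma\backslash W)^J$ by
$$\Psi_R(x,i)=\frac1{\sqrt J}\sum_{y\in\Gamma o,\ |d(x,y)-R|\leq H}\frac{e^{-\delta d(x,y)}}{\sqrt{\rho_i(x,y)}},\qquad1\leq i\leq J .$$
For $z\in\Gamma o$, write $d=d(o,z)$ and use the coordinates $(\tau,j)$ of $[o,z]$. Unfolding gives
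$$\langle\Psi_R,\Psi_T\rangle=\sum_{z\in\Gamma o}e^{-\delta d}K(z),\qquad K(z)=\frac1J\sum_{i=1}^J\int_E\frac{e^{-2\delta j}\,dx}{\sqrt{\rho_i(x,o)\rho_i(x,z)}},$$
where $E=\{x\in W:|\tau+j-R|\leq H,\ |d-\tau+j-T|\leq H\}$. We estimate $K(z)$ in terms of $u=d-R-T$.

\medskip
\noindent{\em Case $|u|>2H$.} On $E$ we have $|u+2j|\leq2H$, hence $j\geq(|u|-2H)/2$. For $j$ in a unit interval, $\tau$ ranges over an interval of length $2H+1$. Lemma \ref{lens}(ii) gives
\begin{equation}\label{K1}
K(z)\leq CHe^{-2\alpha(|u|-2H)} .
\end{equation}

\noindent{\em Case $|u|\leq2H$.} Let $I=[R-H,R+H]\cap[d-T-H,d-T+H]$. Its length is $2H-|u|$, and $I^*\subset[0,d]$. If $x$ lies in exactly one of the sets $E$ and $\{x\in W:\tau\in I\}$, then $\tau$ is within $j$ of one of the four points $R\pm H$, $d-T\pm H$. By Lemma \ref{lens}(ii), the integral of $e^{-2\delta j}$ over such points is $O(1)$.

Now let $x$ lie in both sets. By (\ref{coord}) and Lemma \ref{thick},
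$$A_i\,\rho_i(x,o)=\nu_{o,x}[\tau-A_i,\tau]+O(1+j)=\nu_{o,z}[\tau-A_i,\tau]+O(1+j).$$
In the notation of Lemma \ref{scales} for $\nu=\nu_{o,z}$, this gives $\rho_i(x,o)=\rho_i^-(\tau)+O(\eps(1+j))$. Exchanging $o$ and $z$ gives $\rho_i(x,z)=\rho_i^+(\tau)+O(\eps(1+j))$. By Lemma \ref{lens}(ii) these errors contribute $O(\eps H)$ to $K(z)$. Lemma \ref{scales} then yields
\begin{equation}\label{K2}
K(z)=2H-|u|+O(\eps H).
\end{equation}

\medskip
By the hypothesis on $g$, the measures $N_{o,o}(S+\cdot)/g(S)$ converge vaguely to $\delta\,du$ as $S\to\infty$. By Section 3 they give mass at most $Ce^{\alpha|u|}$ to $[u,u+1]$. So (\ref{K1}) and (\ref{K2}) show that, when $R$ and $T$ are both large,
$$\langle\Psi_R,\Psi_T\rangle=4\delta H^2\,g(R+T)\,(1+O(\eps)).$$
The Cauchy--Schwarz inequality gives $g(R+T)^2\leq(1+O(\eps))\,g(2R)\,g(2T)$. Thus, for every $\eps>0$, the function $G=\log g$ satisfies the hypothesis of Lemma \ref{HU} on some half-line $[R_\eps,\infty[$.

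Since $G=\log f+O(1)$, either $G$ is bounded or $G\to-\infty$. In the first case, $G$ is within $2\eps$ of a bounded convex function on $[R_\eps,\infty[$, for every $\eps$. So $G$ converges, and $g$ is equivalent to a constant.

In the second case, let $G_*$ be the convex envelope of $G$ on $[0,\infty[$. Then $G_*=\log f+O(1)$, so $e^{G_*}$ is a rate function. We show that $G-G_*\to0$. Given $\eps$, choose $R'\geq R_\eps$ with $G(R')\leq\inf_{[0,R_\eps]}G-1$. Let $R$ be large, and let $\ell$ be the chord of $G$ over a segment $[a,b]$ containing $R$. If $a\geq R_\eps$, then $\ell(R)\geq G(R)-2\eps$. If $a<R_\eps$, the slope of $\ell$ tends to $0$ uniformly as $R\to\infty$, so $\ell(R')\geq G(R')$. Then $\ell$ lies above the chord over $[R',b]$, and again $\ell(R)\geq G(R)-2\eps$. Hence $G_*(R)\geq G(R)-2\eps$ for large $R$. \hfill$\Box$

\section{Counting and mixing for divergent groups}

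\subsection{Limit measures}

For $x,y\in X$, consider the measures on $\hat X\times\hat X\times\R$
$$M^R_{x,y}=\frac1{f(R)}\sum_{\gamma\in\Gamma}e^{-\delta d(x,\gamma y)}\,D_{\gamma y}\otimes D_{\gamma^{-1}x}\otimes D_{d(x,\gamma y)-R}.$$
By Proposition \ref{fx} and (\ref{slow}), every sequence tending to infinity has a subsequence $(R_k)$ along which $M^{R}_{o,o}$ converges vaguely. We call such a limit $M$ a {\em limit measure}. It is carried by $\Lambda\times\Lambda\times\R$, it is not zero, and
\begin{equation}\label{bounded}
M(\Lambda\times\Lambda\times[a,a+1])\leq C\qquad(a\in\R).
\end{equation}

If $\gamma o\to\xi$ and $\gamma^{-1}o\to\zeta$, then $d(x,\gamma y)-d(o,\gamma o)$ tends to $b=\B_\xi(x,o)+\B_\zeta(y,o)$. Hence $M^{R_k}_{x,y}$ converges to
\begin{equation}\label{change}
M_{x,y}=\text{the image of }e^{-\delta b}M\text{ under }(\xi,\zeta,u)\mapsto(\xi,\zeta,u+b).
\end{equation}
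If two isometries $h,h'$ satisfy $h\Gamma h'^{-1}=\Gamma$, reindexing the sum gives
\begin{equation}\label{equiv}
M_{hx,h'y}=(h,h',\mathrm{id})_*M_{x,y}.
\end{equation}
In particular, for $\gamma\in\Gamma$ the map
\begin{equation}\label{Tgamma}
T_\gamma(\xi,\zeta,u)=(\gamma\xi,\ \zeta,\ u+\B_\xi(\gamma^{-1}o,o))\quad\text{sends}\quad e^{-\delta\B_\xi(\gamma^{-1}o,o)}M\ \text{ to }\ M .
\end{equation}
We denote by $\lambda_{x,y}$ the projection of $M_{x,y}$ to $\R$. By ``translations'' we mean those of the variable $u$.

The next lemma turns bounds on total masses into absolute continuity.

\begin{lem}\label{dom}
Let $(\mu_x)$ be a conformal density carried by $\Lambda$. Suppose that $\lambda_{x,y}(I)\leq C\|\mu_x\|\,\|\mu_y\|$ for all $x,y\in W$ and all unit intervals $I$. Then
$$M(E\times E'\times I)\leq C'\mu_o(E)\,\mu_o(E')$$
for all Borel sets $E,E'\subset\Lambda$ and all unit intervals $I$.
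\end{lem}

\begin{proof}
Let $\psi,\psi'\geq0$ be continuous on $\hat X$. Put $\Sigma_T=\{x\in W:|d(o,x)-T|\leq1\}$, and let $\xi_T$ be the point of $[o,\xi[$ at distance $T$ from $o$. If $d(x,\xi_T)\leq1$ and $d(y,\zeta_T)\leq1$, then $|b+2T|\leq2$ in (\ref{change}). Integrating over such $x,y\in W$ and using (\ref{vol}), we get as $T\to\infty$
\begin{align*}
\int\psi(\xi)\psi'(\zeta)1_I(u)\,dM&\leq o(1)+Ce^{-2\delta T}\iint_{\Sigma_T^2}\psi(x)\psi'(y)\,\lambda_{x,y}(I-2T+[-2,2])\,dx\,dy\\
&\leq o(1)+C\,Q_T(\psi)\,Q_T(\psi'),
\end{align*}
where
$$Q_T(\psi)=e^{-\delta T}\int_{\Sigma_T}\psi(x)\|\mu_x\|\,dx=\int d\mu_o(\xi)\int_{\Sigma_T}\psi(x)e^{-\delta(T+\B_\xi(x,o))}dx .$$
Split the inner integral according to the integer $k\geq0$ with $k-1\leq T+\B_\xi(x,o)<k$. By Lemma \ref{lens}(iii), the $k$-th piece has weight at most $Ce^{-2\alpha k}$. On it $(x|\xi)_o\geq T-(k+1)/2$, so for fixed $k$ it shrinks to $\xi$ as $T\to\infty$. Hence $\limsup Q_T(\psi)\leq C\mu_o(\psi)$, and the lemma follows.
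\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{ident}
Under the hypotheses of Theorem \ref{main}, every limit measure is a multiple of $\mu_o\otimes\mu_o\otimes du$.
\end{prop}

\begin{proof}
{\em Step 1: translation invariant families.} Suppose that a family $M_{x,y}=\sigma_{x,y}\otimes du$ satisfies (\ref{change}) and (\ref{equiv}). For fixed $y$ and $E$, the measures $\sigma_{x,y}(\cdot\times E)$ form a conformal density in $x$. By Proposition \ref{ergodic}(a) they equal $c_y(E)\mu_x$. The measures $c_y$ form a conformal density in turn. So $\sigma_{x,y}=c\,\mu_x\otimes\mu_y$ for a constant $c$.

\smallskip
{\em Step 2: a uniform bound.} Let $M$ be a limit measure along $(R_k)$. By (\ref{bounded}), the averages of its translates over longer and longer intervals have a vague limit point, which is translation invariant. Relations (\ref{change}) and (\ref{equiv}) are preserved by this operation. By Step 1 there is a constant $\bar c$ such that, for every $x$, the corresponding averages of $\lambda_{x,x}$ tend to $\bar c\,\|\mu_x\|^2du$.

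For $x\in W$, put $q(x)=\limsup_kf_x(R_k)/f(R_k)$. Proposition \ref{fx} and (\ref{slow}) give
$$\lambda_{x,x}[a-C_0,a+C_0]\geq q(x)/2\qquad\text{for every }a\in\R .$$
Averaging over $a$ yields $q(x)\leq4C_0\bar c\,\|\mu_x\|^2$. On the other hand, Propositions \ref{CS} and \ref{fx} give
$$N^*_{x,y}(R_k+a)^2\leq Cf_x(R_k+a)f_y(R_k+a).$$
Therefore, for all $x,y\in W$ and all unit intervals $I$,
$$\lambda_{x,y}(I)\leq C\sqrt{q(x)q(y)}\leq C\|\mu_x\|\,\|\mu_y\| .$$

\smallskip
{\em Step 3: ergodicity.} Let $\chi\geq0$ be continuous with compact support on $\R$. By Lemma \ref{dom}, the convolution $M*\chi$ in the variable $u$ has a bounded density with respect to $\mu_o\otimes\mu_o\otimes du$. Both measures satisfy (\ref{Tgamma}), so this density is invariant under all $T_\gamma$. By Proposition \ref{ergodic}(b) it depends only on $\zeta$. Thus $M*\chi$ is translation invariant for every $\chi$, and so is $M$. Step 1 concludes.
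\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{renewal}}

Theorem \ref{main} follows from Proposition \ref{ident} and the next statement, in which $\Gamma$ need not be divergent.

\begin{prop}\label{conclude}
{\rm (a)} Suppose that every limit measure is translation invariant. Then $v_\Gamma(x,y;R+a)/v_\Gamma(x,y;R)\to e^{\delta a}$ for all $x,y,a$, and $g$ is equivalent to a rate function.

\noindent{\rm (b)} Suppose that every limit measure is a multiple of $\mu_o\otimes\mu_o\otimes du$, for a fixed conformal density $(\mu_x)$ without atoms. Then {\rm (i)--(iv)} of Theorem \ref{main} hold for this density.
\end{prop}

\begin{proof}
For $\psi\in C(\hat X\times\hat X)$ we have
\begin{equation}\label{count}
\frac{e^{-\delta R}}{f(R)}\sum_{d(x,\gamma y)\leq R+a}\psi(\gamma y,\gamma^{-1}x)=\int\psi\,e^{\delta u}1_{u\leq a}\,dM^R_{x,y}.
\end{equation}
By Theorem \ref{coarse}, the range $u\leq-t$ contributes $O(e^{-\delta t})$ in the limit $R\to\infty$. So we may pass to the limit along any sequence defining a translation invariant $M$. For $\psi=1$ the limit is $e^{\delta a}$ times a positive constant independent of $a$. This gives the ratio limit, and Proposition \ref{convex} completes (a).

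\smallskip
{\em Counting.} In case (b), choose a rate function $f_\Gamma\sim\delta g/\|\mu_o\|^2$. Along a sequence with limit measure $c\,\mu_o\otimes\mu_o\otimes du$, formula (\ref{count}) gives $f_\Gamma/f\to c$. So, after replacing $f$ by $f_\Gamma$ in the definition of $M^R_{x,y}$,
\begin{equation}\label{conv}
M^R_{x,y}\longrightarrow\mu_x\otimes\mu_y\otimes du\qquad\text{as }R\to\infty .
\end{equation}
With (\ref{count}), this proves (i) and (ii).

\smallskip
{\em Mixing.} Write $F_i=\sum_\gamma\tilde F_i\circ\gamma$ with $\tilde F_i\in C_c(UX)$. Put $G_i=e^{2\delta(v^-|v^+)_o}\tilde F_i$. Extended by zero on the diagonal, this is a continuous function with compact support on $\partial X\times\partial X\times\R$. The integral in (iii) is $\sum_\gamma I_\gamma(t)$, where
$$I_\gamma(t)=\int\tilde F_1(v)\,\tilde F_2(\gamma^{-1}\phi_tv)\,d\tilde m(v).$$
This term vanishes unless $u=d(o,\gamma o)-t$ lies in a fixed bounded interval.

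Substitute $v^+=\gamma w$ and put $p=2(\gamma^{-1}o|w)_o$. By (\ref{bus}) and conformality,
$$e^{\delta d(o,\gamma o)}I_\gamma(t)=\iiint G_1(v^-,\gamma w,s)\,\tilde F_2(\gamma^{-1}v^-,w,s-u+p)\,e^{\delta p}\,d\mu_o(v^-)\,d\mu_o(w)\,ds .$$
Where the integrand is not zero, the geodesic of $\gamma^{-1}v$ passes near $\gamma^{-1}o$ and then near $o$ on its way to $w$, so $p$ is bounded. Let $(\gamma o,\gamma^{-1}o,u)$ tend to $(\xi,\zeta,u_0)\in\Lambda\times\Lambda\times\R$. Then $\gamma w\to\xi$ for $w\neq\zeta$, and $\gamma^{-1}v^-\to\zeta$ for $v^-\neq\xi$. By dominated convergence, the last integral tends to the value at $(\xi,\zeta,u_0)$ of the continuous function
$$\Phi(\xi,\zeta,u)=\iiint G_1(v^-,\xi,s)\,G_2\big(\zeta,w,s-u+2(\zeta|w)_o\big)\,d\mu_o(v^-)\,d\mu_o(w)\,ds .$$
By (\ref{conv}), $\sum_\gamma I_\gamma(t)/f_\Gamma(t)$ tends to $\int\Phi\,d\mu_o\,d\mu_o\,du=\tilde m(\tilde F_1)\,\tilde m(\tilde F_2)$. This is (iii).

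\smallskip
{\em Periodic orbits.} We argue as in \cite[Chapter 5]{R1}. The sum in (iv) is the sum of $\int\tilde F_1(\gamma^-,\gamma^+,s)\,ds$ over the primitive hyperbolic $\gamma\in\Gamma$ of translation length $\ell(\gamma)\leq R$, where $\gamma^\pm$ are the fixed points. Only axes meeting a fixed compact set contribute. Including the proper powers therefore adds $O(Re^{\delta R/2})$, which is negligible.

For such elements, as $d(o,\gamma o)\to\infty$, the points $\gamma^{\pm1}o$ approach $\gamma^\pm$, and
$$\ell(\gamma)=\B_{\gamma^+}(\gamma^{-1}o,o)=d(o,\gamma o)-2(\gamma^-|\gamma^+)_o+o(1).$$
Conversely, if $(\gamma o,\gamma^{-1}o)$ is close enough to a pair of distinct boundary points, then $\gamma$ is hyperbolic with fixed points close to them. By (\ref{conv}) and the tail bound following (\ref{count}), the sum divided by $e^{\delta R}f_\Gamma(R)$ tends to
$$\iiint\Big(\int\tilde F_1(\zeta,\xi,s)\,ds\Big)e^{\delta u}1_{u\leq2(\xi|\zeta)_o}\,du\,d\mu_o(\xi)\,d\mu_o(\zeta)=\frac{\tilde m(\tilde F_1)}{\delta}.$$
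This is (iv).
\end{proof}

\begin{proof}[Proof of Corollary \ref{renewal}]
We have $P_\Gamma(x,y,s)=s\int_0^\infty e^{-sR}v_\Gamma(x,y;R)\,dR$. Since $\Gamma$ is divergent, Theorem \ref{main}(i) gives, as $z\to0^+$,
$$P_\Gamma(x,y,\delta+z)\sim\|\mu_x\|\,\|\mu_y\|\int_0^\infty e^{-zR}f_\Gamma(R)\,dR .$$
For a monotone function $h\geq0$ and $\kappa>0$, Karamata's theorem and the monotone density theorem \cite[\S1.7]{BGT} say that $\int_0^\infty e^{-zR}h(R)\,dR\sim z^{-\kappa}L(1/z)$ if and only if $h(R)\sim R^{\kappa-1}L(R)/c_\kappa$. Apply this to $h=\|\mu_x\|\,\|\mu_y\|f_\Gamma$.
\end{proof}

\section{Counting for regular covers}

We prove Theorem \ref{covers}. The groups $\Gamma$ and $\Gamma_0$ have the same limit set. So $\Gamma_0$ acts cocompactly on $W$, and $\omega_\Gamma=\delta_{\Gamma_0}$. A non-elementary normal subgroup of a divergent group has exponent strictly greater than half that of the group \cite{MYJ}. As $\Gamma_0$ is divergent, $\Gamma$ satisfies (G).

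\subsection{Translation invariance}

Since the origin $o$ is arbitrary, part (i) follows from Proposition \ref{conclude}(a) and the next statement. It is a relative of the theorem of Ledrappier and Sarig on horocycle flows of periodic surfaces \cite{LS}. The proof is short here because (\ref{equiv}) also holds for $h=h'\in\Gamma_0$.

\begin{prop}\label{normal}
Every limit measure $M$ is translation invariant.
\end{prop}

\begin{proof}
On the set $\{\xi\neq\zeta\}$, replace $u$ by the coordinate $t=u-2(\xi|\zeta)_o$. We have
$$\B_\xi(x,o)+\B_\zeta(x,o)=2(\xi|\zeta)_x-2(\xi|\zeta)_o .$$
So by (\ref{change}) and (\ref{equiv}), the measure $e^{2\delta(\xi|\zeta)_o}M$ is invariant under $(\xi,\zeta,t)\mapsto(h\xi,h\zeta,t)$ for $h\in\Gamma_0$. Disintegrate it as $\theta_{\xi,\zeta}(dt)\,d\sigma(\xi,\zeta)$, with $\int e^{-|t|}d\theta_{\xi,\zeta}=1$. By (\ref{bounded}), $\sigma$ is a Radon measure on the pairs of distinct points of $\Lambda$. Both $\sigma$ and the map $(\xi,\zeta)\mapsto\theta_{\xi,\zeta}$ are $\Gamma_0$-invariant.

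View $(\xi,\zeta)$ as the geodesic from $\zeta$ to $\xi$. Then $\sigma\otimes ds$ induces a finite flow-invariant measure on the compact non-wandering set of $\Gamma_0\backslash UX$, and $\theta$ is a flow-invariant map. We apply Hopf's argument. By the ergodic theorem and the density of continuous functions, a bounded invariant function is an almost everywhere limit of forward time averages of continuous functions. Such an average, defined everywhere as an upper limit, depends only on the $\Gamma_0$-orbit of the forward endpoint. Apply this to $\int\chi\,d\theta_{\xi,\zeta}$ for countably many $\chi\in C_c(\R)$. We obtain a set $Z$ of full $\sigma$-measure on which $\theta_{\xi,\zeta}$ depends only on $\Gamma_0\xi$.

By (\ref{Tgamma}), the following holds for $\sigma$-almost every $(\xi,\zeta)$ and every $\gamma\in\Gamma$ with $\gamma\xi\neq\zeta$. The pair $(\gamma\xi,\zeta)$ is in $Z$, and $\theta_{\gamma\xi,\zeta}$ is proportional to the translate of $\theta_{\xi,\zeta}$ by
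$$t(\gamma)=\B_\xi(\gamma^{-1}o,o)-2(\gamma\xi|\zeta)_o+2(\xi|\zeta)_o .$$
But $\theta_{\gamma\xi,\zeta}=\theta_{\xi,\zeta}$. So $t(\gamma)$ belongs to the closed subgroup of those translations which send $\theta_{\xi,\zeta}$ to a multiple of itself.

If $\gamma$ is hyperbolic with $\gamma^-\neq\xi$ and $\gamma^+\neq\zeta$, then $t(\gamma^{k+1})-t(\gamma^k)\to\ell(\gamma)$. Every hyperbolic element of $\Gamma$ has a conjugate of this kind. By non-arithmeticity the subgroup is $\R$. Hence $\theta_{\xi,\zeta}$ is a multiple of $e^{\beta t}dt$ for some $\beta=\beta(\xi,\zeta)$. Letting $a\to\pm\infty$ in (\ref{bounded}) shows that $\beta=0$ almost everywhere.

Thus $M$ is translation invariant on $\{\xi\neq\zeta\}$. The map $T_\gamma$ commutes with translations and sends $\{\xi=\zeta,\ \gamma\xi\neq\xi\}$ into this set. Since $\Gamma$ has no global fixed point, (\ref{Tgamma}) gives the invariance on $\{\xi=\zeta\}$ as well.
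\end{proof}

\subsection{Amenable deck groups}

If $\Gamma_0/\Gamma$ is amenable, then $\delta=\delta_{\Gamma_0}$ by a theorem of Roblin \cite{R2}. So the Patterson density $(\mu_x)$ of $\Gamma_0$ is a conformal density of $\Gamma$ without atoms. By cocompactness, $\|\mu_x\|$ is bounded below on $W$.

By normality, $N_{hx,hx}=N_{x,x}$ for $h\in\Gamma_0$. Hence $N^*_{x,x}\leq Cf$ uniformly for $x\in W$. By Proposition \ref{CS}, $N^*_{x,y}\leq Cf$ uniformly for $x,y\in W$, and Lemma \ref{dom} applies. With Proposition \ref{normal}, it shows that every limit measure has the form $\varphi(\xi,\zeta)\,\mu_o\otimes\mu_o\otimes du$.

By (\ref{change}) and (\ref{equiv}), $\varphi$ is invariant under the diagonal action of $\Gamma_0$. It is therefore constant, by Proposition \ref{ergodic}(a) for $\Gamma_0$. Proposition \ref{conclude}(b) gives part (ii) of Theorem \ref{covers}. \hfill$\Box$

\section{Proof of Theorem \ref{sharp}: construction of irregular divergent groups}

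Fix $\delta\in\,]0,1/2[$ and $o\in\Hyp^2$. We construct a free group with large clusters of generators of equal displacement. As in \cite{DPPS}, divergence is obtained by adjusting one parameter.

For an isometry $s$ with $so\neq o$, the half-plane $\Delta(s)=\{x:d(x,so)\leq d(x,o)\}$ is seen from $o$ under an angle comparable to $e^{-d(o,so)/2}$. Consider a set of generators and their inverses whose half-planes have disjoint closures. By ping-pong, they freely generate a discrete group, and $wo\in\Delta(s)$ for every reduced word $w$ beginning with $s$. So deleting the first letter of $w$ does not increase $d(o,wo)$. By inversion, neither does deleting the last one. Hence
\begin{equation}\label{letter}
d(o,wo)\geq d(o,so)\qquad\text{for every letter $s$ of $w$}.
\end{equation}
We also use that two points $x,y$ making an angle $\vartheta$ at $o$ satisfy
\begin{equation}\label{angle}
d(x,y)\geq d(o,x)+d(o,y)+2\log\sin(\vartheta/2).
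\end{equation}

For $t\geq2$, let $a_t$ and $b_t$ be translations of length $t$ along two fixed perpendicular axes through $o$. Since $\tanh1>1/\sqrt2$, the four half-planes of $a_2^{\pm1},b_2^{\pm1}$ have disjoint closures. They contain those of $a_t^{\pm1},b_t^{\pm1}$. Choose a fifth half-plane $\Delta_0$, not containing $o$, whose closure is disjoint from theirs.

\subsection{The clusters}

In the interior of the boundary arc of $\Delta_0$, choose arcs $I_k$, $k\geq1$, such that the length of $I_k$ and its distance to the other arcs are comparable to $2^{-k}$. Put $q_k=\eps4^{-k}$. Choose an increasing sequence $R_k$ such that the numbers $m_k=q_ke^{\delta R_k}$ are integers and $R_kq_k^2\to\infty$.

Mark $2m_k$ equally spaced directions in $I_k$. Choose $m_k$ generators {\em of level $k$} such that the points $s^{\pm1}o$ lie in these directions, at distance $R_k$ from $o$. Since $\delta<1/2$, we can take $R_k$ so large that $e^{-R_k/2}$ is much smaller than the spacing $2^{-k}/m_k$. All the half-planes then lie in $\Delta_0$ and have disjoint closures. Let $\Gamma'$ be the group generated by all levels.

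Let $w\in\Gamma'\setminus\{1\}$. Order the letters $s$ of level $k$ for which $sw$ is reduced by the angle between $s^{-1}o$ and $wo$. The $i$-th angle is at least $i2^{-k}/(Cm_k)$. By (\ref{angle}) and $2\delta<1$,
$$\sum_{s:\ sw\text{ reduced}}\frac{e^{-\delta d(o,swo)}}{e^{-\delta d(o,wo)}}\leq C\sum_ke^{-\delta R_k}\sum_{i\leq2m_k}\Big(\frac{2^km_k}{i}\Big)^{2\delta}\leq C\sum_k2^kq_k .$$
The same bound holds for $w=1$, and it is at most $1/3$ if $\eps$ was chosen small. Hence
$$\sum_{w\in\Gamma'\setminus\{1\}}e^{-\delta d(o,wo)}\leq\frac12 .$$

\subsection{From convergence to divergence}

Each element of $\Gamma_t=\langle a_t,b_t\rangle*\Gamma'$ is a reduced word in {\em blocks}. A block is one of $a_t^{\pm1},b_t^{\pm1}$ or an element of $\Gamma'\setminus\{1\}$, and no two consecutive blocks belong to $\Gamma'$. Let $Z_p(t)$ be the sum of $e^{-\delta d(o,wo)}$ over the words with $p$ blocks. It is finite and continuous in $t$.

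If $ww'$ is reduced as a word in blocks, then $w^{-1}o$ and $w'o$ lie in two different half-planes among our five. By (\ref{angle}), $d(o,ww'o)\geq d(o,wo)+d(o,w'o)-C$. Conversely, any two words can be joined by one of the blocks $a_t^{\pm1},b_t^{\pm1}$. With the triangle inequality we obtain, uniformly for $t$ in a compact set,
$$Z_{p+p'}\leq C_1Z_pZ_{p'},\qquad Z_pZ_{p'}\leq CZ_{p+p'+1}\leq C'Z_{p+p'} .$$
Here $C_1\geq1$ depends only on $\delta$ and on the five half-planes. So $Z_p(t)\asymp\rho(t)^p$ locally uniformly in $t$, where $\rho(t)=\lim Z_p(t)^{1/p}$ is continuous and $\rho(t)\leq C_1Z_1(t)$.

The sum over $\Gamma'\setminus\{1\}$ above is $O(\eps)$. We fix $\eps$ so that it is also less than $1/(2C_1)$. Then $\rho(t)\leq4C_1e^{-\delta t}+1/2<1$ for large $t$. The words in $a_2,b_2$ alone give $\rho(2)\geq3e^{-2\delta}>1$. Choose $t$ with $\rho(t)=1$ and put $\Gamma=\Gamma_t$.

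Then $Z_p\asymp1$, so $P_\Gamma(o,o,\delta)=\infty$. Let $s>\delta$, and let $Z_p^{(s)}$ be the corresponding sum with exponent $s$. By discreteness $Z_p^{(s)}\to0$, and these sums are submultiplicative up to a constant, so they decay exponentially. Thus $\Gamma$ is divergent with exponent $\delta$.

\subsection{Irregularity}

Let $\Gamma_{(k)}$ be generated by $a_t$, $b_t$ and the levels below $k$. Consider the products $s_1\gamma_1\cdots s_p\gamma_p$, where the $s_i$ are among the $m_k$ generators of level $k$ and $\gamma_i\in\Gamma_{(k)}$. They are pairwise distinct. So for $s>\delta$,
$$\sum_{p\geq1}\big(m_ke^{-sR_k}P_{\Gamma_{(k)}}(o,o,s)\big)^p\leq P_\Gamma(o,o,s)<\infty .$$
Letting $s\to\delta$ gives $P_{\Gamma_{(k)}}(o,o,\delta)\leq1/q_k$.

By (\ref{letter}), every $\gamma\in\Gamma$ with $d(o,\gamma o)<R_k$ lies in $\Gamma_{(k)}$. Therefore $g(R)=e^{-\delta R}v_\Gamma(o,o;R)$ satisfies
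$$\int_0^{R_k}g(R)\,dR\leq\frac1{\delta q_k},\qquad g(R_k)\geq m_ke^{-\delta R_k}=q_k .$$
If $g$ were comparable to a non-increasing function, the integral would be at least $R_kq_k/C$ for large $k$. This contradicts $R_kq_k^2\to\infty$. \hfill$\Box$

\end{document}
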